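\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent{\bf Proof}. }{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Av}{\mathcal{R}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Symmetry and Classification of Entire Solutions for Time-Delayed Nonlocal Dispersion Equations Without Comparison Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
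\maketitle

\begin{abstract}
We consider the monostable equation
\[
u_t-J\ast u+u+d(u)=\int_{\R^n}f_\beta(y)\,b(u(t-\tau,x-y))\,dy,\qquad (t,x)\in\R\times\R^n,
\]
and its analogues with other symmetric L\'evy dispersals. The birth rate need not be monotone, and the kernel may be heavy-tailed in some or all directions. Under the usual assumption that finite minimal speeds are attained at regular decay rates, we prove that the entire solutions with infimum zero are exactly the functions
\[
u(t,x)=\Phi\big(e^{\omega(p)t+p\cdot x}\sigma(dp)\big).
\]
Here $\omega$ is the dispersion relation, $\Phi$ is one fixed continuous function, and $\sigma$ is a uniquely determined finite measure on the set of decay rates of planar waves, critical waves included. This covers Nicholson's blowflies equation with arbitrarily large birth rate and delay, and it determines all traveling waves, planar or not. Heavy tails force symmetry: these solutions are constant in every direction orthogonal to the exponential moments of the kernel. For monotone nonlinearities of Fisher-KPP type we prove this symmetry with no assumption on the tails, and we find exactly the directions in which all solutions of the Cauchy problem become flat.

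\medskip\noindent AMS: 35K57, 35B08, 35B53, 45G10, 92D25
\end{abstract}

\tableofcontents

\section{Introduction}

A species whose individuals move by jumps and reproduce after a maturation time $\tau\ge0$ is modeled by
\begin{equation}\label{eqJ}
u_t-J\ast u+u+d(u(t,x))=\int_{\R^n}f_\beta(y)\,b(u(t-\tau,x-y))\,dy .
\end{equation}
Here $J$ is an even continuous probability density, and $d$ and $b$ are the death and birth rates. For $\beta>0$, $f_\beta(y)=(4\pi\beta)^{-n/2}e^{-|y|^2/4\beta}$, and $f_0$ is the Dirac mass. The choice $d(u)=u^2$, $b(u)=u$, $\tau=\beta=0$ gives the Fisher-KPP equation with nonlocal dispersion. The choice $d(u)=\delta u$, $b(u)=\mathsf{p}ue^{-au}$ gives Nicholson's blowflies equation.

Our arguments allow $J\ast u-u$ to be replaced by the generator $\mathcal L$ of a weakly continuous convolution semigroup of probability measures $(\pi_t)_{t\ge0}$. We therefore study
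\begin{equation}\label{eq}
u_t-\mathcal Lu+d(u(t,x))=\int_{\R^n}f_\beta(y)\,b(u(t-\tau,x-y))\,dy .
\end{equation}
The nonlinearities satisfy, for some $M>0$:
\begin{enumerate}
\item[(H$_1$)] $b,d\in C^2[0,M]$, $b(0)=d(0)=0$, $b'(0)>d'(0)\ge0$, and $0<b\le d(M)$ on $(0,M]$;
\item[(H$_2$)] $d'\ge d'(0)$ and $|b'|\le b'(0)$ on $[0,M]$;
\item[(H$_3$)] $d$ is convex and $b$ is concave on some interval $[0,s_0]$, $s_0>0$.
\end{enumerate}
Since $b$ may decrease, \eqref{eq} has no comparison principle in general. We speak of the {\it monotone case} if moreover $d$ is convex on $[0,M]$, $b$ is concave and nondecreasing on $[0,M]$, and $b(M)=d(M)$. We then write $u_+=M$. On the dispersal we assume:
\begin{enumerate}
\item[(J$_1$)] each $\pi_t$ is even, and on each compact subset of $\HH:=(0,\infty)\times\R^n$ the measure $\pi_t(dx)\,dt$ dominates a positive multiple of Lebesgue measure.
\end{enumerate}
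This holds for every kernel in \eqref{eqJ}, because $J\ast J$ is bounded below near $0$. It also holds for $\Delta$ and $-(-\Delta)^{\alpha/2}$. The tails are described by
\[
\psi(p)=\log\int e^{-p\cdot y}\pi_1(dy)\in[0,\infty],\qquad
\N=\{p:\psi(p)<\infty\},\qquad E=\operatorname{span}\N .
\]
For \eqref{eqJ}, $\psi(p)=\int J(y)e^{-p\cdot y}dy-1$. The set $\N$ is convex and symmetric, so its interior $\N^\circ$ relative to $E$ contains $0$. For $p\in\N$, the function $e^{\omega(p)t+p\cdot x}$ solves the equation linearized at $0$, where $\omega=\omega(p)$ is the unique real root of
\begin{equation}\label{disp}
\omega=\psi(p)-d'(0)+b'(0)e^{\beta|p|^2-\omega\tau}.
\end{equation}
We have $\omega(p)\ge\omega_0:=\omega(0)>0$. Some of our results use a second assumption.
\begin{enumerate}
\item[(J$_2$)] For each unit vector $\e\in E$, the minimal speed $c_*(\e)=\inf\{\omega(\lambda\e)/\lambda:\lambda>0,\ \lambda\e\in\N\}$ is attained at some $\lambda_*(\e)$ with $\lambda_*(\e)\e\in\N^\circ$.
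\end{enumerate}
This holds whenever $\N$ is open in $E$, since $\omega(\lambda\e)/\lambda$ then tends to infinity at both ends of its range. Examples are compactly supported, Gaussian and Laplace kernels, all kernels without any exponential moment, and products of such kernels in separate variables.

An {\it entire solution} is a continuous function $u:\R\times\R^n\to[0,M]$ satisfying \eqref{eq} in Duhamel form on every time interval. For \eqref{eqJ} these are the classical solutions. Planar waves $\phi(x\cdot\e+ct)$ are the simplest examples.

Huang, Mei and Wang \cite{HMW} studied the planar waves of \eqref{eqJ} in the monotone case, and proved that they attract solutions which differ from them initially by a weighted integrable perturbation. Stability for non-monotone $b$ is studied in \cite{Solar,XJHMY}. Uniqueness of planar waves under a Lipschitz condition like (H$_2$) goes back to Diekmann and Kaper \cite{DK}; see also \cite{AGT,CC}. All of this concerns solutions that already have the leading edge of one planar wave. The local large-time profiles of a general solution are entire solutions. So the question behind the stability theory is whether planar waves account for all the ways in which the species can invade.

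For $u_t=\Delta u+f(u)$ with concave $f$, Hamel and Nadirashvili \cite{HN1,HN2} built entire solutions by mixing planar waves. They classified those which stay away from the critical speed, and conjectured that their family is dense among all entire solutions. Related results are in \cite{AHLTZ,BGKM,HR,Z}. The conjecture was recently proved by Guo, Wang and Zhou \cite{GWZ}, who also obtain a measure representation of the critical solutions. Their proof uses the order structure of the solution set and comparison with a radial entire solution. With nonlocal dispersion or delay, entire solutions have been constructed from finitely many waves \cite{LSW,LWW,SZLW}, but we know of no classification, even for $n=1$. For heavy-tailed dispersal it is known that traveling waves fail to exist and solutions accelerate \cite{CR,G,Y}. Stretching of fronts and flattening for particular classes of data are proved in \cite{GHR,RT}.

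We answer the question for \eqref{eq}. Under (J$_1$) and (J$_2$), every entire solution that comes close to $0$ is a nonlinear mixture of planar waves, with a unique mixing measure, and every finite measure occurs. This is a nonlinear counterpart of the Choquet--Deny theorem \cite{CD}, by which positive solutions of a linear convolution equation are mixtures of exponentials. We also prove a symmetry theorem that has no counterpart for the Laplacian and does not need (J$_2$).

The classification is proved by writing \eqref{eq} as a convolution equation in space-time and applying the linearized kernel $k$ times. The resulting mass grows at most like $\sqrt k$. A suitable first moment of it is almost conserved, because the steps of a random walk can be permuted, and its limit is the measure. These two quantities are modeled on the additive and derivative martingales of branching processes \cite{AS,LS}. If two solutions have the same measure, the positive and negative parts of their difference cancel in a fixed proportion at every dyadic scale. This cancellation replaces the comparison principle.

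Section 2 states the results. Section 3 treats the linearized equation, and Section 4 gives two a priori estimates, the first of which proves the symmetry theorem. The classification is proved in Section 5. Section 6 contains applications.

The letters $C$ and $c$ denote positive constants that may change from line to line. We write $s^\pm=\max\{\pm s,0\}$, $B(z,r)$ for an open ball, $\e_0=(1,0)\in\R\times\R^n$, and $K^k$ for the $k$-th convolution power of a measure $K$. For a compact set $P$, $\mathcal M(P)$ is the space of finite nonnegative measures on $P$ with the weak topology, and $|\sigma|=\sigma(P)$.

\section{Entire Solutions and Their Classification}

Hypotheses (H$_1$)--(H$_3$) and (J$_1$) are in force throughout. Under (J$_2$), put
\[
P=\{0\}\cup\{\lambda\e:\ \e\in E,\ |\e|=1,\ 0<\lambda\le\lambda_*(\e)\}.
\]
Let $\gamma(p)=\omega(p)-p\cdot\nabla\omega(p)$ on $\N^\circ$. We shall see that $P=\{\gamma\ge0\}$ is compact, and that $\gamma$ vanishes exactly at the critical decay rates $\lambda_*(\e)\e$.

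\begin{theorem}[Classification]\label{main}
Assume (J$_2$). There are a number $\eps_1>0$ and a continuous function $\Phi:\mathcal M(P)\to[0,M]$ such that the functions
\begin{equation}\label{formula}
u_\sigma(t,x)=\Phi\big(e^{\omega(p)t+p\cdot x}\sigma(dp)\big),\qquad\sigma\in\mathcal M(P),
\end{equation}
have the following properties.
\begin{enumerate}
\item[(i)] Every entire solution satisfies either $\inf u\ge\eps_1$ or $\inf u=0$. The map $\sigma\mapsto u_\sigma$ is a homeomorphism from $\mathcal M(P)$ onto the set of entire solutions with $\inf u=0$, equipped with locally uniform convergence.
\item[(ii)] Let $\sigma=\sum_i s_i\delta_{p_i}$ be a finite sum with $s_i>0$ and $\gamma(p_i)>0$. Then $u_\sigma$ is the only entire solution such that, for some $C,\vartheta>0$,
\[
|u-y|\le Cy^{1+\vartheta},\qquad\mbox{where }\ y(t,x)=\sum_i\frac{s_i}{\gamma(p_i)}e^{\omega(p_i)t+p_i\cdot x}.
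\]
\item[(iii)] $\Phi(\sigma_j)\to0$ if and only if $|\sigma_j|\to0$. In the monotone case, $u_+$ is the only entire solution with positive infimum, and $\Phi(\sigma_j)\to u_+$ if and only if $|\sigma_j|\to\infty$.
\end{enumerate}
\end{theorem}

Since $P\subset E$, every $u_\sigma$ is constant along $E^\perp$. In the monotone case this holds whatever the tails are.

\begin{theorem}[Symmetry for arbitrary kernels]\label{sym}
In the monotone case, without assuming (J$_2$), every entire solution is nondecreasing in $t$ and satisfies
\[
u(t,x+v)=u(t,x)\qquad\mbox{for all }v\in E^\perp.
\]
In particular, if the dispersal has no exponential moment, every entire solution is independent of $x$.
\end{theorem}

By a {\it traveling wave} with velocity $\cc\in\R^n$ we mean an entire solution $\phi(x+\cc t)$ with $\phi\not\equiv0$ and $\inf\phi=0$. No monotonicity, shape or limit is prescribed. Let $\Theta(\cc)$ be the maximum of $\cc\cdot\e/c_*(\e)$ over unit vectors $\e\in E$, with $\Theta=0$ if $E=\{0\}$.

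\begin{theorem}[All traveling waves]\label{waves}
Assume (J$_2$). The traveling waves with velocity $\cc$ are the $u_\sigma$ with $\sigma\ne0$ supported in $P_\cc=\{p\in P:\omega(p)=\cc\cdot p\}$. The planar ones correspond to multiples of Dirac masses. Moreover:
\begin{enumerate}
\item[$\bullet$] if $\Theta(\cc)<1$, there is no wave;
\item[$\bullet$] if $\Theta(\cc)=1$, or if $\Theta(\cc)>1$ and $\dim E=1$, there is exactly one wave up to translation, and it is planar;
\item[$\bullet$] if $\Theta(\cc)>1$ and $\dim E\ge2$, then $P_\cc$ is infinite, and there is an infinite-dimensional family of nonplanar waves.
\end{enumerate}
\end{theorem}

\begin{theorem}[Arbitrary initial data]\label{cauchy}
Suppose that $\beta>0$, or that $\pi_t$ has a density for all $t>0$. Let $u$ solve \eqref{eq} for $t>0$, with continuous data $u_0:[-\tau,0]\times\R^n\to[0,M]$.
\begin{enumerate}
\item[$\bullet$] For any $t_j\to\infty$ and $x_j\in\R^n$, a subsequence of $u(t_j+\cdot,x_j+\cdot)$ converges locally uniformly to an entire solution. Under (J$_2$), the limit is either bounded below by $\eps_1$ or equal to some $u_\sigma$.
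\item[$\bullet$] In the monotone case, without assuming (J$_2$), the relation
\[
\lim_{t\to\infty}\ \sup_{x\in\R^n}|u(t,x+v)-u(t,x)|=0
\]
holds for all data $u_0$ if and only if $v\in E^\perp$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
\
\begin{enumerate}
\item By \eqref{formula}, a Dirac mass at $p\ne0$ gives a planar wave of speed $\omega(p)/|p|$, and a Dirac mass at $0$ gives a spatially homogeneous solution. The solutions in (ii) are thus finite superpositions of these, and by (i) they are dense. This is the Hamel--Nadirashvili statement for \eqref{eq}. For the local equation with concave reaction and no delay, it is due to \cite{GWZ}.
\item In the coordinate $\sigma$ the nonlinear flow is the linear flow $\sigma\mapsto e^{\omega t}\sigma$. This remains true when the solution oscillates forever behind the front.
\item By (iii), $u_\sigma$ is small exactly where the log-convex function $\int e^{\omega(p)t+p\cdot x}\sigma(dp)$ is small. In the monotone case, each level set $\{u_\sigma=s\}$, $0<s<u_+$, therefore lies within a bounded time shift of the boundary of a convex subset of space-time, uniformly in $\sigma$.
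\end{enumerate}
\end{remark}

\section{The Linearized Equation in Space-Time}

\subsection*{Integral form}

Fix $\eta>\max d'$. Add $\eta u$ to both sides of \eqref{eq}, apply Duhamel's formula on $(-\infty,t]$, and set $U(z)=u(-z)$. Thus $\e_0$ now points to the past. Entire solutions become the continuous functions $U:\R^{1+n}\to[0,M]$ with
\begin{equation}\label{conv}
U=\T U:=\K_1g_1(U)+\K_2g_2(U),\qquad \K_iY(z)=\int Y(z+y)K_i(dy),
\end{equation}
where
\begin{align*}
g_1(s)&=\frac{\eta s-d(s)}{\eta-d'(0)}, & K_1&=(\eta-d'(0))e^{-\eta t}\pi_t(dx)1_{t>0}\,dt,\\
g_2(s)&=\frac{b(s)}{b'(0)}, & K_2&=b'(0)e^{-\eta(t-\tau)}(\pi_{t-\tau}\ast f_\beta)(dx)1_{t>\tau}\,dt.
\end{align*}
We call such functions {\it solutions}. Put $K=K_1+K_2$ and $\K=\K_1+\K_2$. By (H$_1$), $\T$ preserves the range $[0,M]$. By (H$_2$) the $g_i$ are $1$-Lipschitz, so
\begin{equation}\label{lip}
|\T U-\T U'|\le\K|U-U'|.
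\end{equation}
By (J$_1$),
\begin{equation}\label{pos}
K\ge K_1\ge c_Q1_Q\,dz\qquad\mbox{for every compact }Q\subset\HH.
\end{equation}

We shall use monotone minorants, as in \cite{T}. There are concave nondecreasing functions $h_i$ and constants $C_0>0$, $\eps_0\in(0,1]$ such that, on $[0,M]$,
\begin{equation}\label{hi}
h(s):=\frac{s}{1+C_0s}\le h_i(s)\le g_i(s)\le s,\qquad \eps_0g_i(s)\le h_i(\eps_0s).
\end{equation}
In the monotone case take $h_i=g_i$ and $\eps_0=1$. Otherwise take $h_i(s)=g_i(\min\{s,s_1\})$, with $s_1\le s_0$ so small that $g_i$ increases on $[0,s_1]$ and $g_i\ge g_i(s_1)$ on $[s_1,M]$. The constant $C_0$ exists because $h_i(s)=s+O(s^2)$ and $h_i>0$ on $(0,M]$. For the last inequality let $\eps_0\le s_1/M$. If $s\le s_0$, it follows from concavity. If $s>s_0$, then $g_i(s)\le s-n_i$ with $n_i=s_0-g_i(s_0)\ge0$. When $n_i=0$ we have $h_i(\eps_0s)=\eps_0s$. When $n_i>0$ we have $h_i(\eps_0s)\ge\eps_0s-C_0\eps_0^2M^2\ge\eps_0(s-n_i)$ for small $\eps_0$.

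For $\zeta=(r,p)$ define the convex function $\kappa$ by
\begin{equation}\label{kappa}
e^{\kappa(\zeta)}=\int e^{-\zeta\cdot z}K(dz)=\frac{\eta-d'(0)+b'(0)e^{\beta|p|^2-r\tau}}{r+\eta-\psi(p)}.
\end{equation}
It is $+\infty$ unless $r+\eta>\psi(p)$. We have $\kappa(0)>0$, and the zeros of $\kappa$ are the points $\zeta(p):=(\omega(p),p)$, $p\in\N$.

The first lemma says that the linear equation spreads at infinite speed along $E^\perp$.

\begin{lemma}\label{heavy}
Let $y_0\in(0,\infty)\times E^\perp$, and let $\rho$ be the uniform probability measure on $B(y_0,r)$, where $r>0$ is small enough depending on $y_0$. For each $L>0$ there are integers $N,k\ge1$ and a restriction $K_\flat$ of $K$ to a bounded set such that $K_\flat^N\ge L\rho^k$.
\end{lemma}

\begin{proof}
Put $t_0=-\partial_r\kappa(\omega_0,0)>0$ and $a=\omega_0t_0/3$. Let $\xi$ be the multiple of $y_0$ with time component $t_0$. If $\zeta=(s,p)$ and $\kappa(\zeta)<\infty$, then $p\in E$. Hence, by \eqref{kappa} and convexity,
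\[
\kappa(\zeta)+\zeta\cdot\xi\ge\kappa(s,0)+st_0\ge3a .
\]
The lower bound in Cram\'er's theorem holds without moment assumptions \cite[Corollary 6.1.6]{DZ}. For the finite measure $K$ it states that, for every $\delta>0$,
\[
\liminf_{j\to\infty}\frac1j\log K^j(B(j\xi,\delta j))\ge\inf_\zeta\,[\kappa(\zeta)+\zeta\cdot\xi]\ge3a .
\]
Let the bounded set defining $K_\flat$ contain $B(\xi,t_0/2)$. Then $K_\flat^l\ge e^{-Cl}dz$ on $B(l\xi,lt_0/8)$. To see this at a point $z$, use \eqref{pos} and keep only the paths whose $i$-th point lies in $B(iz/l,t_0/8)$.

Choose an integer $q\ge C/a$, and take $j=ql$ and $\delta=t_0/(16q)$. For large $l$, and then a large bounded set, $K_\flat^j(B(j\xi,lt_0/16))\ge e^{2aql}$. So, with $N=(q+1)l$,
\[
K_\flat^N\ge e^{aql}dz\qquad\mbox{on }B(N\xi,lt_0/16).
\]
Choose $k$ with $|ky_0-N\xi|\le|y_0|$. Then $k\le C(y_0)l$. For small $r$ and large $l$, $\rho^k$ is therefore supported in this ball. Its density is at most $|B(y_0,r)|^{-1}$, and it suffices to take $l$ large.
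\end{proof}

\subsection*{The cone of propagation}

In the rest of this section we assume (J$_2$) and work on $\X=\R\times E$, of dimension $\nu\ge1$. Functions on $\X$ are identified with functions constant along $E^\perp$, and $K$ is replaced by its projection on $\X$.

The function $\kappa$ is smooth, with positive definite Hessian, on the open convex set $\mathcal U=\{(r,p):p\in\N^\circ,\ r+\eta>\psi(p)\}$, which contains $0$. Hence $m=-\nabla\kappa$ is a diffeomorphism of $\mathcal U$ onto an open set. Differentiating $\kappa(\zeta(p))=0$ gives, on $\N^\circ$,
\begin{equation}\label{mean}
m(\zeta(p))=m_0(p)(1,-\nabla\omega(p)),\quad m_0>0,\quad \zeta(p)\cdot m(\zeta(p))=m_0\gamma,\quad D^2\omega>0 .
\end{equation}
Along a ray, $\partial_\lambda\gamma(\lambda\e)=-\lambda\,\e\cdot D^2\omega\,\e<0$ and $\partial_\lambda(\omega(\lambda\e)/\lambda)=-\gamma/\lambda^2$. By the implicit function theorem $\lambda_*$ is continuous. So $P=\{\gamma\ge0\}$ is compact, and $\{\gamma>0\}$ is dense in it.

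Fix a compact neighborhood $P'\subset\N^\circ$ of $P$ in $E$, and put
\[
Z=\zeta(P),\qquad Z'=\zeta(P'),\qquad\Sigma=m(Z),\qquad\Lambda(z)=\min_{\zeta\in Z'}\zeta\cdot z .
\]
The function $\Lambda$ is concave, Lipschitz and positively homogeneous, and
\begin{equation}\label{slope}
\Lambda(z+y)\ge\Lambda(z)+\Lambda(y),\qquad\Lambda(\e_0)=\omega_0 .
\end{equation}

\begin{lemma}\label{cone}
$\Lambda$ is smooth near $\Sigma$. If $z\ne0$ and $\min_Z\zeta\cdot z\ge0$, then $z=s\,m(\zeta)$ and $\Lambda(z)=\zeta\cdot z$ for some $s>0$ and $\zeta\in Z$. Consequently $e^{-\Lambda^+(z)}\le\max_Ze^{-\zeta\cdot z}$ on $\X$.
\end{lemma}

\begin{proof}
Let $z=s(1,-\nabla\omega(p))$ with $s>0$ and $p\in P'$. Convexity of $\omega$ gives $\Lambda(z)=\zeta(p)\cdot z=s\gamma(p)$. As $(s,p)$ are smooth coordinates near $\Sigma$, the first claim follows.

On the segment from $0$ to any point of $\{\zeta\in\mathcal U:\kappa\le0\}$, the first zero of $\kappa$ satisfies $\zeta\cdot m(\zeta)\ge0$, and so lies in $Z$. Thus, if $\min_Z\zeta\cdot z\ge0$, a minimizer over $Z$ also minimizes $\zeta\cdot z$ over $\{\zeta\in\mathcal U:\kappa\le0\}$. The Lagrange condition gives $z=s\,m(\zeta)$, and then $\Lambda(z)=\zeta\cdot z$ by the first paragraph. If instead $\min_Z\zeta\cdot z<0$, the last claim is trivial.
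\end{proof}

\subsection*{Estimates on paths}

A $k$-step path has steps $X_1,\dots,X_k$ and positions $S_j=X_1+\dots+X_j$. We put $T_k=1+\sum|X_i|$ and write $\bK$ for the measure $K^{\otimes k}$ on paths. For $\zeta\in\mathcal U$,
\begin{equation}\label{tilt}
\PP_\zeta=e^{-k\kappa(\zeta)-\zeta\cdot S_k}\,\bK
\end{equation}
is the law of a random walk whose steps have mean $m(\zeta)$.

Let $B_*=B(3\e_0,1)\subset\X$, and let $Q_*$ be a unit cube of $E^\perp$. By \eqref{pos}, the original kernel on $\R^{1+n}$ dominates $c_01_{B_*\times Q_*}dz$ for some $c_0>0$. On $\X$ this gives $K=c_01_{B_*}dz+K'$ with $K'\ge0$. We record for each step which summand it comes from, and call it {\it marked} if it comes from the first. Fix a compact neighborhood $\mathcal O\subset\mathcal U$ of $Z'$. For $\zeta\in\mathcal O$, a step is marked with $\PP_\zeta$-probability at least $2\theta_0>0$. A block of $l$ steps is {\it regular} if at least $\theta_0l$ of them are marked. It fails to be regular with probability at most $e^{-cl}$.

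\begin{lemma}\label{net}
Let $Z''$ be $Z$ or $Z'$, and let $q\ge0$. For every set $G$ of $k$-step paths,
\[
\int_GT_k^q\max_{\zeta\in Z''}e^{-\zeta\cdot S_k}\,d\bK\le C_qk^{q+\nu+1}\sup_{\zeta\in Z''}\PP_\zeta(G)^{1/2}.
\]
\end{lemma}

\begin{proof}
Where $2^{j-1}\le T_k<2^j$, the maximum is at most $e$ times the sum over a $2^{-j}$-net of $Z''$, which has at most $C2^{j\nu}$ points. Since $\kappa=0$ on $Z''$, this part of the integral is at most $C2^{-j}\sup_{Z''}\mathbb E_\zeta[T_k^{q+\nu+1}1_G]$. Sum over $j$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{local}
The following hold uniformly for $\zeta\in\mathcal O$, with $m=m(\zeta)$.
\begin{enumerate}
\item[(i)] For large $k$, $\PP_\zeta(S_k\in dz,\ \mbox{the path is regular})$ has a continuous density $q_k\le Ck^{-\nu/2}$, and $q_k\ge ck^{-\nu/2}$ on $B(km,2\sqrt k)$.
\item[(ii)] Given $\eps,L>0$, for $k\ge k_0(\eps,L)$ we have, on $B(km,L\sqrt k)$,
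\[
\PP_\zeta\Big(S_k\in dz,\ \max_{j\le k}\big|S_j-\tfrac jkS_k\big|\le\eps\sqrt k\Big)\ge c(\eps,L)\,k^{-\nu/2}dz .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Given the marks, the marked steps are independent, with density proportional to $e^{-\zeta\cdot y}1_{B_*}$. The modulus of its Fourier transform is at most $(1+c|\xi|^2)^{-1/2}$. Fourier inversion gives $q_k\le Ck^{-\nu/2}$ and $|\nabla q_k|\le Ck^{-(\nu+1)/2}$. The functions $k^{\nu/2}q_k(km+\sqrt k\,x)$ are thus equi-Lipschitz. By the central limit theorem they converge locally uniformly to a Gaussian density. This theorem, like Donsker's theorem below, applies uniformly on $\mathcal O$, because third moments are bounded and the covariance is continuous and nondegenerate.

(ii) Let $l=\lfloor\delta k\rfloor$, and split the last $2l$ steps into two blocks. By (i), $q_l\ast q_l\ge cl^{-\nu/2}$ on $B(2lm,\sqrt l)$. By Kolmogorov's inequality, the centered partial sums of one block leave $B(0,\eps\sqrt k/8)$ with probability at most $C\delta/\eps^2$. The other block, when regular, has density at most $Cl^{-\nu/2}$. So for small $\delta$, after both such exits are excluded, the sum of the two blocks still has density at least $\frac c2l^{-\nu/2}$ on $B(2lm,\sqrt l)$.

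Fix $z_0\in B(km,L\sqrt k)$. By Donsker's theorem, with probability at least $c(\delta,L)$ we have $|S_j-\frac jkz_0|\le\sqrt l/4$ for all $j\le k-2l$. In that case, for $z\in B(z_0,1)$,
\[
|z-S_{k-2l}-2lm|\le1+\sqrt l\,\big(\tfrac14+2L\sqrt\delta\big)<\sqrt l
\]
if $\delta$ is small and $k$ is large. A path completed by two blocks as above and ending at $z$ satisfies $|S_j-\frac jkz|\le1+\sqrt l/4+2\delta L\sqrt k+\eps\sqrt k/4\le\eps\sqrt k$ for all $j$. This proves (ii).
\end{proof}

\section{Harnack Inequality and A Priori Decay}

The first estimate is on $\R^{1+n}$ and does not use (J$_2$). Its proof maximizes the ratio of a solution and its translate. This device is familiar from the Choquet--Deny theorem and from the proof of monotonicity in time in \cite{HN2}.

\begin{proposition}[Harnack inequality along $E^\perp$]\label{harnack}
Every solution satisfies $\eps_0U(z+y_0)\le U(z)$ for all $z\in\R^{1+n}$ and $y_0\in[0,\infty)\times E^\perp$.
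\end{proposition}

\begin{proof}
The operator $\widetilde\T Y=\K_1h_1(Y)+\K_2h_2(Y)$ preserves order. By \eqref{hi},
\begin{equation}\label{sandwich}
\widetilde\T U\le U,\qquad\widetilde\T(\eps_0U)\ge\eps_0U .
\end{equation}
So $\widetilde\T^kU$ decreases to a Borel function $V$ with $V=\widetilde\T V$ and $\eps_0U\le V\le U$. By \eqref{pos} and \eqref{hi},
\begin{equation}\label{weakH}
\int_QV(z+y)\,dy\le C_QV(z)\qquad\mbox{for every compact }Q\subset\HH .
\end{equation}
Let $y_0$ and $\rho$ be as in Lemma \ref{heavy}, with $\operatorname{supp}\rho\subset\HH$, and put $\Av Y(z)=\int Y(z+y)\rho(dy)$. By \eqref{weakH} there is a least $\theta\ge0$ with $\Av V\le\theta V$. We claim that $\theta\le1$. This gives $\eps_0\Av U\le U$, and the proposition follows from the continuity of $U$ on letting $r\to0$.

Suppose that $\theta>1$, and let $D=\theta V-\Av V\ge0$. There are points $z_j$ with $V(z_j)>0$ and $D(z_j)/V(z_j)\to0$. Jensen's inequality gives $\Av V\le\widetilde\T(\Av V)$, so
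\[
D\ge\sum_i\K_i\big[\theta h_i(V)-h_i(\Av V)\big].
\]
At each point, $\Av V=\theta'V$ with $0\le\theta'\le\theta$. There the bracket is at least
\[
(\theta-\max\{1,\theta'\})\,h_i(V)\ge\frac{\theta-1}{\theta}\cdot\frac{(\theta-\theta')V}{1+C_0M}=cD .
\]
Hence $D\ge c\K D$, and $\Av D\le CD$ by \eqref{pos}. Since $\theta^kV-\Av^kV=\sum_{i<k}\theta^{k-1-i}\Av^iD$, we obtain
\begin{equation}\label{ratio}
\Av^kV(z_j)/V(z_j)\to\theta^k\qquad\mbox{for every }k .
\end{equation}
As $\Av^kV\le M$, this forces $V(z_j)\to0$.

Apply Lemma \ref{heavy} with $L=4\theta$, and let $\K_\flat$ be the operator associated with $K_\flat$. Put $Y_0=\Av V/\theta\le V$ and $Y_{i+1}=\K_\flat h(Y_i)$. Then $Y_i\le V$ for all $i$. By \eqref{weakH}, $Y_0(z_j+y)\le CV(z_j)$ for $y$ in any fixed bounded subset of $\overline\HH$. So all the arguments of $h$ that occur in $Y_N(z_j)$ tend to $0$ uniformly. For large $j$,
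\[
V(z_j)\ge Y_N(z_j)\ge\tfrac12\K_\flat^NY_0(z_j)\ge2\Av^{k+1}V(z_j),
\]
which contradicts \eqref{ratio}.
\end{proof}

In the monotone case $\eps_0=1$. Taking $y_0=(0,\pm v)$ and $y_0=(s,0)$ proves Theorem \ref{sym}.

\medskip
We now assume (J$_2$) and return to $\X$. A {\it quasi-solution} is a Borel function $V:\X\to[0,M]$ such that, at every point,
\[
\K h(V)\le V\le\K V .
\]
Every solution on $\X$ is a quasi-solution.

\begin{proposition}[A priori decay]\label{decay}
There are constants $\eps_1,A,\Gamma_0>0$ such that every quasi-solution with $V(0)<\eps_1$ satisfies
\[
V(z)\le\Gamma_0(1+|z|)^Ae^{-\Lambda^+(z)}\qquad\mbox{for almost every }z\in\X .
\]
\end{proposition}

\begin{proof}
Put $\underline V(z)=\inf_{B(z,1)}V$ and $A_1=3+\nu/2$. We first show that, if $\Lambda(z)\ge0$ and $|z|$ is large, then
\begin{equation}\label{travel}
\underline V(z')\ge|z|^{-A_1}\min\{1,e^{\Lambda(z)}\underline V(z'+z)\}\qquad\mbox{for all }z' .
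\end{equation}
We may take $z'=0$. Let $a$ denote the minimum. Write $z=s\,m(\zeta)$ as in Lemma \ref{cone}, and let $k=\lceil s\rceil$, which is comparable to $|z|$. With $C_1=\max_Z|\zeta|$, the half-space $\Pi=\{y:\zeta\cdot y\ge-C_1\}$ contains $B(0,1)$ and $B(z,1)$. Define
\[
Y_0(y)=\frac ak\,e^{-C_1-\zeta\cdot y}1_{B(z,1)}(y),\qquad Y_{j+1}=\frac{1_\Pi\,\K Y_j}{1+C_0/k}.
\]
Then $Y_0\le V$, and $Y_j\le k^{-1}e^{-C_1-\zeta\cdot y}1_\Pi\le1/k$. Hence $Y_{j+1}\le\K h(Y_j)$, and $Y_j\le V$ for all $j$. For $y\in B(0,1)$ we get
\[
V(y)\ge\frac{ca}k\,\PP_\zeta\big(y+S_k\in B(z,1),\ y+S_j\in\Pi\mbox{ for all }j\le k\big).
\]
We use the cyclic shift argument of \cite{S}. If the steps are shifted cyclically to start after an index minimizing $\zeta\cdot(S_j-\frac jkS_k)$, the new path satisfies $\zeta\cdot S_j\ge\frac jk\zeta\cdot S_k$ for all $j$. It then stays in $\Pi$, since its endpoints do. The probability is thus at least $k^{-1}\PP_\zeta(y+S_k\in B(z,1))\ge ck^{-1-\nu/2}$, by Lemma \ref{local}. This proves \eqref{travel}.

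Next let $z_1=k_1m(\zeta(0))$. Since $\zeta(0)\cdot m(\zeta(0))>0$, \eqref{tilt} and Lemma \ref{local} give $\K^{k_1}1_{B(z_1,1)}\ge4$ on $B(0,1)$ for a large fixed $k_1$. As $h(s)/s\to1$ when $s\to0$, there is $\eps_1\in(0,1)$ such that
\[
\underline V(z')\ge\min\{\eps_1,2\underline V(z'+z_1)\}\qquad\mbox{for all }z'.
\]
If $V(0)<\eps_1$, it follows that $\underline V(lz_1)\le2^{-l}$ for all integers $l\ge0$.

For large $|z|$, take $l=\lceil(A_1+1)\log_2|z|\rceil$ and $\tilde z=z-lz_1$, so that $2^{-l}<|\tilde z|^{-A_1}$. If $\Lambda(\tilde z)\ge0$, then \eqref{travel} with $z'=lz_1$ gives $\underline V(z)\le e^{-\Lambda(\tilde z)}$. Otherwise we use $\underline V\le M$. Since $\Lambda$ is Lipschitz, there is $A$ such that
\[
\underline V\le CF\quad\mbox{on }\X,\qquad F(z):=(1+|z|)^Ae^{-\Lambda(z)}.
\]

Finally put $\overline V(z)=\int_{B_*}V(z+y)dy$. Applying \eqref{pos} on $B(3\e_0,2)$ gives $\overline V\le C\underline V\le CF$. We have $F(z+y)\le F(z)F(y)$. Lemma \ref{net}, applied to the paths with no marked step, therefore gives $(\K')^j\overline V\le Ce^{-cj}F$, where $\K'$ is associated with $K'$. Iterating $V\le c_0\overline V+\K'V$ yields $V\le CF+(\K')^jV$. The integral of the last term over $z+B_*$ is $(\K')^j\overline V(z)$, which tends to $0$. So $V\le\min\{M,CF\}$ almost everywhere.
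\end{proof}

\section{Proof of the Classification}

We assume (J$_2$) in Steps 1--5. Steps 1--4 take place on $\X$, and Step 5 reduces the problem on $\R^{1+n}$ to $\X$.

\medskip\noindent{\bf Step 1. Mass and first moment}\medskip

A Borel function $W$ is {\it $\Gamma$-tempered} if $0\le W\le\Gamma(1+|z|)^Ae^{-\Lambda^+(z)}$ everywhere. It is a {\it subsolution} if $R_W:=\K W-W\ge0$. Constants below depend on tempered functions only through $\Gamma$.

Since $\Lambda^+(z+y)\ge\Lambda^+(z)-\Lambda^-(y)$, translation and $\K$ preserve temperedness. Fix $\vartheta_0\in(0,1]$ with $(1+\vartheta_0)Z'\subset\mathcal U$. A quasi-solution satisfies $0\le R_V\le C_0\K(V^2)$ and $V^2\le CV^{1+\vartheta_0}$. If it is tempered, then
\begin{equation}\label{small}
V^2+R_V\le C(1+|z|)^{2A}e^{-(1+\vartheta_0)\Lambda^+(z)} .
\end{equation}

Call a set $G$ of $k$-step paths, $k\ge2$, {\it negligible} if
\[
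\int_GT_k^{2A+3}e^{-\Lambda^+(S_k)}d\bK\le Ck^{-10}.
\]
For fixed $\delta>0$ and large constants $C_2$ and $A_*$, the following sets are negligible:
\begin{enumerate}
\item[(N1)] $\operatorname{dist}(S_k/k,\Sigma)\ge\delta$;
\item[(N2)] $\max|X_i|>\log^2k$, or $\sum|X_i|^3>C_2k$;
\item[(N3)] a given block of at least $\log^2k$ steps is not regular;
\item[(N4)] $\Lambda(S_k)<-A_*\log k$.
\end{enumerate}
Indeed, by the Chernoff and Hoeffding bounds, the first three have $\PP_\zeta$-probability smaller than any power of $1/k$, uniformly on $Z$. So Lemmas \ref{cone} and \ref{net} apply. On the fourth, $e^{-\Lambda^+}\le k^{-A_*}e^{-\Lambda}$, and we use Lemma \ref{net} with $Z'$.

Define
\[
[W,F]_k=\int W(S_k)F(S_k/k)\,d\bK
\]
and
\[
\mu_k(W)=\K^kW(0),\qquad a_k(W)=[W,\Lambda^+]_k,\qquad r_k(W)=[R_W,\Lambda1_{\{k\Lambda>A_*\log k\}}]_k .
\]
Lemma \ref{net} gives $\mu_k\le Ck^{A+\nu+1}$. For a subsolution, $r_k\ge0$ and $\mu_{k+1}-\mu_k=\K^kR_W(0)\ge0$. By \eqref{small} we may enlarge $A_*$ so that every tempered quasi-solution satisfies
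\begin{equation}\label{rsmall}
r_k(V)\le Ck^{-10},\qquad a_k(V^2)\le C\frac{\log k}k\mu_k(V)+Ck^{-10}.
\end{equation}

The measure $\bK$ and the point $S_k$ are invariant under permutations of the steps. Write $\operatorname{av}$ for the average over these permutations. The mean and variance of sampling without replacement give, outside the permutation-invariant set (N2),
\begin{equation}\label{perm}
\operatorname{av}\frac{S_j}j=\frac{S_k}k,\qquad\operatorname{av}\Big|S_j-\frac jkS_k\Big|^2\le\frac jk\sum|X_i|^2\le Cj .
\end{equation}
The first identity holds for all paths. Fix $\widetilde\Lambda\in C_c^\infty(\X)$ equal to $\Lambda$ near $\Sigma$, and let $\|\cdot\|$ be the supremum norm.

\begin{lemma}\label{step}
Let $W$ be a tempered subsolution, and let $\varphi\in C^2_b(\X)$. Then
\begin{align*}
&\big|[W,\widetilde\Lambda\varphi]_{k+1}-[W,\widetilde\Lambda\varphi]_k-[R_W,\widetilde\Lambda\varphi]_k\big|\\
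&\quad\le\frac C{k^2}\Big\{\|\varphi\|_{C^1}\mu_{k+1}+\|D^2\varphi\|\Big([W,|\widetilde\Lambda|]_{k+1}+\frac{\mu_{k+1}}k\Big)\Big\}+C\|\varphi\|_{C^2}k^{-10}.
\end{align*}
\end{lemma}

\begin{proof}
Put $F=\widetilde\Lambda\varphi$, $\xi=S_{k+1}/(k+1)$ and $\chi=S_k/k-\xi=(\xi-X_{k+1})/k$. The left side is the modulus of $\int W(S_{k+1})\,(F(\xi+\chi)-F(\xi))\,d\bK$. In the Taylor expansion, the linear term integrates to zero because $\operatorname{av}\chi=0$. The remainder is at most
\[
C|\chi|^2\big(\|\varphi\|_{C^1}+(|\widetilde\Lambda(\xi)|+|\chi|)\|D^2\varphi\|\big).
\]
Outside (N2) we have $\operatorname{av}|\chi|^q\le Ck^{-q}$ for $q=2,3$, and the result follows.
\end{proof}

\begin{lemma}\label{two}
Let $W$ be a tempered subsolution. For $2\le N\le N'$ and every $\delta>0$,
\begin{gather}
\Big|a_{N'}-a_N-\sum_{k=N}^{N'-1}r_k\Big|\le CN^{-1/5}\max_{N\le k\le N'}\frac{\mu_k}{k^{3/4}}+CN^{-9},\label{conserve}\\
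\mu_N\le C_\delta\sqrt N\,a_N+\delta\mu_{2N}+C_\delta N^{-10}.\label{spread}
\end{gather}
\end{lemma}

\begin{proof}
By (N1) and (N4),
\begin{equation}\label{layer}
\begin{split}
[W,|\widetilde\Lambda-\Lambda^+|]_k&\le C\frac{\log k}k\mu_k+Ck^{-10},\\
[R_W,|\widetilde\Lambda-\Lambda1_{\{k\Lambda>A_*\log k\}}|]_k&\le C\frac{\log k}k(\mu_{k+1}-\mu_k)+Ck^{-10}.
\end{split}
\end{equation}
Sum Lemma \ref{step} with $\varphi=1$. If $x$ is the maximum in \eqref{conserve}, summation over dyadic blocks bounds $\sum_{k=N}^{N'-1}\frac{\log k}k(\mu_{k+1}-\mu_k)$ by $CxN^{-1/4}\log N$. The other errors are bounded in the same way, up to $CN^{-9}$. This gives \eqref{conserve}.

It suffices to prove \eqref{spread} for large $N$. Let $G=\{|\Lambda(S_N)|\le\eps\sqrt N\}$. By (N4) and $W\le\K^NW$,
\[
\mu_N\le\eps^{-1}\sqrt N\,a_N+\int_GW(S_{2N})\,d\bK+CN^{-10},
\]
where the integral is over $2N$-step paths. By \eqref{perm}, the paths with $|S_N-\frac12S_{2N}|>L\sqrt N$ contribute at most $CL^{-2}\mu_{2N}+CN^{-10}$.

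For the other paths, we may assume by (N1) and (N3) that both halves are regular and that $z=S_{2N}$ equals $2Nm(\zeta)$ for some $\zeta\in\mathcal O$. By Lemma \ref{local}(i), the joint density of $(S_N,S_{2N})$ at $(y,z)$ is at most $CN^{-\nu}e^{2N\kappa(\zeta)+\zeta\cdot z}$. By \eqref{slope}, the admissible points $y$ fill a volume of at most $C\eps L^{\nu-1}N^{\nu/2}$. The same lemma gives $K^{2N}(dz)\ge cN^{-\nu/2}e^{2N\kappa(\zeta)+\zeta\cdot z}dz$. These paths thus contribute at most $C\eps L^{\nu-1}\mu_{2N}$. Choose $L$ large and then $\eps$ small.
\end{proof}

\begin{lemma}\label{sqrt}
A tempered quasi-solution satisfies $a_k\le C$ and $\mu_k\le C\sqrt k$ for $k\ge2$.
\end{lemma}

\begin{proof}
Put $x_N=\max_{2\le k\le N}k^{-3/4}\mu_k$ and $q=A+\nu+1$, so that $x_N\le CN^q$. By \eqref{rsmall} and \eqref{conserve}, $a_k\le C(1+x_k)$. For $2\le k\le N$, \eqref{spread} gives
\[
k^{-3/4}\mu_k\le C_\delta k^{-1/4}(1+x_k)+2\delta x_{2N}\le C'_\delta+\tfrac12x_N+2\delta x_{2N}.
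\]
Hence $x_N\le2C_\delta'+4\delta x_{2N}$. Take $4\delta=2^{-q-1}$ and iterate. This gives $x_N\le C$, and so $a_N\le C$. Now \eqref{spread} reads $\mu_N\le C\sqrt N+\delta\mu_{2N}$, and a second iteration finishes the proof.
\end{proof}

The next lemma is of Phragm\'en--Lindel\"of type.

\begin{lemma}\label{PL}
Let $W_j$ be $\Gamma$-tempered subsolutions with $\mu_k(W_j)\le\Gamma\sqrt k$ for $k\ge2$. If $\lim_{N}\limsup_{j}a_N(W_j)=0$, then $\lim_j\mu_k(W_j)=0$ for each $k\ge0$. In particular $W_j(0)\to0$.
\end{lemma}

\begin{proof}
Let $\bar a_k$ and $\bar\mu_k$ denote the upper limits in $j$, and put $\bar x_N=\sup_{k\ge N}k^{-3/4}\bar\mu_k<\infty$. In \eqref{conserve} use $r_k\ge0$, let $j\to\infty$, and then let $N'\to\infty$. We get $\bar a_N\le C\bar x_N+CN^{-9}$. Now \eqref{spread} with $\delta=1/8$ gives
\[
\bar x_N\le\big(CN^{-1/4}+\tfrac14\big)\bar x_N+CN^{-9}.
\]
So $\bar x_N\le CN^{-9}$ for large $N$, and $\bar\mu_N\to0$. As $\bar\mu_N$ is nondecreasing, it vanishes identically.
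\end{proof}

\noindent{\bf Step 2. The measure of a solution}

\begin{lemma}\label{trace}
For every tempered quasi-solution $V$ there is a unique $\sigma(V)\in\mathcal M(P)$ such that, for $\varphi\in C_b^2(\X)$ and $N\ge2$,
\begin{equation}\label{rate}
\begin{split}
&\Big|[V,\Lambda^+\varphi]_N-\int_P\varphi\big(m(\zeta(p))\big)\,m_0(p)\,\sigma(V)(dp)\Big|\\
&\qquad\le C\Big(\frac{\log N}{\sqrt N}\|\varphi\|+\frac{\|\nabla\varphi\|}{\sqrt N}+\frac{\|D^2\varphi\|}N\Big).
\end{split}
\end{equation}
The measure $\sigma(V)$ depends only on the restriction of $V$ to $\HH$.
\end{lemma}

\begin{proof}
By Lemma \ref{sqrt}, \eqref{rsmall} and \eqref{layer}, we have $[V,|\widetilde\Lambda|]_k\le C$ and
\[
[V,|\widetilde\Lambda-\Lambda^+|]_N+\sum_{k\ge N}[R_V,|\widetilde\Lambda|]_k\le C\frac{\log N}{\sqrt N}.
\]
Summing Lemma \ref{step} over $k\ge N$ shows that $[V,\Lambda^+\varphi]_N$ converges at the stated rate. As functionals of $\varphi$, these are nonnegative measures of bounded mass. By (N1) their limit is a measure on $\Sigma$. Finally, $p\mapsto m(\zeta(p))$ is a homeomorphism of $P$ onto $\Sigma$, and $K$ is carried by $\HH$.
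\end{proof}

\noindent{\bf Step 3. The measure determines the solution}

\begin{proposition}\label{unique}
Let $U_j$ and $U_j'$ be $\Gamma$-tempered solutions such that $\sigma(U_j)-\sigma(U_j')\to0$ weakly. Then $\mu_k(|U_j-U_j'|)\to0$ for every $k\ge0$.
\end{proposition}

\begin{proof}
We omit the index $j$, and put $w=U-U'$ and $W=|w|$. By \eqref{lip}, $W$ is a tempered subsolution, and $\mu_k(W)\le C\sqrt k$ by Lemma \ref{sqrt}. We verify the hypothesis of Lemma \ref{PL}. Fix $L\ge2$ and let $N$ be large. Below, $C$ is independent of $L$, and $o(1)$ tends to $0$ as $N\to\infty$ for fixed $L$, uniformly in $j$. Define
\[
\Omega=\{\Lambda\ge\sqrt N/L\},\qquad\K_\Omega Y=1_\Omega\K Y,\qquad\Xi=\min\{\K_\Omega^Nw^+,\ \K_\Omega^Nw^-\}.
\]
The function $\Xi$ measures the cancellation between $w^+$ and $w^-$ in $N$ steps. We estimate $a_N(\Xi)$ from both sides.

\smallskip
{\it Upper bound.} Let $R=R_W+R_U+R_{U'}$. Since $2w^\pm=W\pm w$, we have $\K_\Omega w^\pm\le w^\pm+1_\Omega R$. Iterating, and using $\min\{w^+,w^-\}=0$, we get $\Xi\le\sum_{i<N}\K^i(1_\Omega R)$. Thus
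\[
a_N(\Xi)\le\sum_{k=N}^{2N-1}\int\Lambda^+(S_N/N)\,(1_\Omega R)(S_k)\,d\bK .
\]
If $S_k\in\Omega$, then \eqref{perm} gives, outside (N2),
\[
\operatorname{av}\Lambda^+(S_N/N)\le\Lambda(S_k/k)+C/\sqrt N\le CL\,\Lambda(S_k/k).
\]
Also $\sqrt N/L>A_*\log(2N)$. By \eqref{rsmall} and \eqref{conserve},
\begin{equation}\label{upper}
a_N(\Xi)\le CL\sum_{k=N}^{2N-1}r_k(W)+o(1)\le CL\big(a_{2N}(W)-a_N(W)\big)+o(1).
\end{equation}

\smallskip
{\it Matching $w^+$ and $w^-$.} Identify $\X$ with $\R^\nu$. Take $0\le\varphi_*\in C_c^\infty(B(0,\nu))$ whose integer translates sum to $1$. For $i\in\mathbb Z^\nu$ put
\[
\xi_i=\frac{Li}{\sqrt N},\qquad\varphi_i(\xi)=\varphi_*\Big(\frac{\sqrt N}L\xi-i\Big),\qquad\alpha_i^\pm=[w^\pm,\Lambda^+\varphi_i]_{2N}.
\]
By (N1), we may restrict all sums to the finitely many $i$ with $\xi_i=m(\zeta_i)$ for some $\zeta_i\in\mathcal O$, at the cost of $o(1)$. Apply \eqref{rate} to $U$ and $U'$ with $\varphi=\sum_i\operatorname{sgn}(\alpha_i^+-\alpha_i^-)\varphi_i$. Since $\|\nabla\varphi\|\le C\sqrt N/L$ and $\|D^2\varphi\|\le CN/L^2$,
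\[
\sum_i|\alpha_i^+-\alpha_i^-|\le C/L+o(1)+\epsilon_j,
\]
where $\epsilon_j\to0$ as $j\to\infty$ for fixed $N$ and $L$.

Let $\tilde\alpha_i^\pm$ be the part of $\alpha_i^\pm$ due to regular paths with $\Lambda(S_{2N})\ge2\sqrt N/L$. The parts removed add up to at most $\mu_{2N}(W)/(L\sqrt N)+o(1)\le C/L+o(1)$. Therefore
\begin{equation}\label{match}
a_{2N}(W)\le2\sum_i\min\{\tilde\alpha_i^+,\tilde\alpha_i^-\}+C/L+o(1)+\epsilon_j .
\end{equation}

\smallskip
{\it Lower bound.} Let $D_i=B(2N\xi_i,2\nu L\sqrt N)\cap\{\Lambda\ge2\sqrt N/L\}$. Only indices with $D_i\ne\emptyset$ contribute to \eqref{match}. For these put
\[
\Lambda_i=\frac1{2N}\sup_{D_i}\Lambda,\qquad I_i^\pm=\int_{D_i}e^{\zeta_i\cdot z}w^\pm(z)\,dz .
\]
By Lemma \ref{local}(i),
\begin{equation}\label{cell}
\tilde\alpha_i^\pm\le C\Lambda_iN^{-\nu/2}e^{2N\kappa(\zeta_i)}I_i^\pm .
\end{equation}
We have $\Lambda(\xi_i)\ge\Lambda_i-CL/\sqrt N$. By \eqref{slope}, for a large constant $C_3$,
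\[
\Lambda\ge N\Lambda_i+2\sqrt N\quad\mbox{on}\quad B_i:=B(N\xi_i+C_3L\sqrt N\,\e_0,\sqrt N).
\]
The balls $B_i$ are disjoint because $L\ge2$.

Let $y\in B_i$ and $z\in D_i$. Then $|z-y-N\xi_i|\le CL\sqrt N$. By concavity, $\Lambda\ge2\sqrt N/L$ on the segment $[y,z]$, so a tube of radius $c\sqrt N/L$ around it lies in $\Omega$. Lemma \ref{local}(ii) and \eqref{tilt} give, on $B_i$,
\begin{align*}
\K_\Omega^Nw^\pm(y)&\ge c_LN^{-\nu/2}e^{N\kappa(\zeta_i)-\zeta_i\cdot y}I_i^\pm,\\
K^N(dy)&\ge c_LN^{-\nu/2}e^{N\kappa(\zeta_i)+\zeta_i\cdot y}dy .
\end{align*}
Integrate $\Xi\,\Lambda/N$ over each $B_i$, whose volume is $cN^{\nu/2}$, and compare with \eqref{cell}. This gives
\begin{equation}\label{lower}
a_N(\Xi)\ge c_L\sum_i\min\{\tilde\alpha_i^+,\tilde\alpha_i^-\}.
\end{equation}

\smallskip
{\it Conclusion.} By \eqref{upper}, \eqref{match} and \eqref{lower}, there is $C_L\ge1$ such that
\[
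C_La_N(W)\le(C_L-1)a_{2N}(W)+C/L+o(1)+\epsilon_j .
\]
The number $\bar a=\limsup_N\limsup_ja_N(W)$ is finite by Lemma \ref{sqrt}. It satisfies $C_L\bar a\le(C_L-1)\bar a+C/L$, that is, $\bar a\le C/L$. Since $L$ is arbitrary, $\bar a=0$, and Lemma \ref{PL} applies.
\end{proof}

\noindent{\bf Step 4. Construction of $\Phi$}\medskip

Let $\mathcal A\subset\mathcal M(P)$ be the dense set of finite sums $\sigma=\sum s_i\delta_{p_i}$ with $s_i>0$ and $\gamma(p_i)>0$. For such a measure put $\zeta_i=\zeta(p_i)$ and $Y(z)=\sum s_i\gamma(p_i)^{-1}e^{-\zeta_i\cdot z}$.

\begin{lemma}\label{atoms}
For $\sigma\in\mathcal A$ there is exactly one solution $U_\sigma$ on $\R^{1+n}$ with $|U_\sigma-Y|\le CY^{1+\vartheta}$ for some $C,\vartheta>0$. It is a tempered function on $\X$, and $\sigma(U_\sigma)=\sigma$.
\end{lemma}

\begin{proof}
For a bounded function, the condition persists when $\vartheta$ is decreased. By \eqref{mean}, $\kappa((1+\vartheta)\zeta_i)<0$ for small $\vartheta>0$. So $G=\sum e^{-(1+\vartheta)\zeta_i\cdot z}$, which is comparable to $Y^{1+\vartheta}$, satisfies $\K G\le\varrho G$ with $\varrho<1$. By \eqref{lip}, $\T$ contracts the distance $\sup|U-U'|/G$. This gives uniqueness.

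Let $U_0=\min\{Y,M\}$. Then $|U_0-Y|+|g_i(U_0)-Y|\le C\min\{Y,Y^2\}\le CG$. As $\K Y=Y$, we get $|\T U_0-U_0|\le CG$. So $\T^kU_0$ converges locally uniformly to the required solution, and $U_\sigma\le\min\{Y,M\}\le Ce^{-\Lambda^+}$. Finally $a_k(G)\le C\varrho^k$, while the law of large numbers and \eqref{mean} give
\[
[Y,\Lambda^+\varphi]_k=\sum_i\frac{s_i}{\gamma(p_i)}\mathbb E_{\zeta_i}(\Lambda^+\varphi)(S_k/k)\to\sum_is_im_0(p_i)\varphi(m(\zeta_i)).
\]
Hence $\sigma(U_\sigma)=\sigma$.
\end{proof}

Define $\Phi(\sigma)=U_\sigma(0)$ on $\mathcal A$. By uniqueness,
\begin{equation}\label{equiv}
U_\sigma(z)=\Phi\big(e^{-\zeta(p)\cdot z}\sigma(dp)\big).
\end{equation}

\begin{lemma}\label{bounded}
For each $S>0$, the solutions $U_\sigma$ with $\sigma\in\mathcal A$ and $|\sigma|\le S$ are tempered with a common constant.
\end{lemma}

\begin{proof}
We claim that $\Phi(\sigma)<\eps_1$ when $|\sigma|$ is small enough. Otherwise there are $\sigma_j\in\mathcal A$ with $|\sigma_j|\to0$ and $\Phi(\sigma_j)\ge\eps_1$. Let $l_j\ge0$ be the last integer with $U_{\sigma_j}(l_j\e_0)\ge\eps_1$. Replacing $\sigma_j$ by $e^{-l_j\omega}\sigma_j$, we may assume that $l_j=0$. Then $U_{\sigma_j}(\e_0)<\eps_1$. By Proposition \ref{decay} and continuity, these solutions are tempered with a common constant. Proposition \ref{unique} with $U_j'=0$ gives $\Phi(\sigma_j)\to0$, a contradiction.

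Since $|e^{-t\omega}\sigma|\le e^{-t\omega_0}|\sigma|$, there is $t=t(S)$ with $U_\sigma(t\e_0)<\eps_1$ whenever $|\sigma|\le S$. Apply Proposition \ref{decay} at $t\e_0$.
\end{proof}

We can now prove Theorem \ref{main} for solutions on $\X$.

\smallskip
{\it Existence.} If $\sigma_j\in\mathcal A$ converges weakly, then $\Phi(\sigma_j)$ is a Cauchy sequence, by Lemma \ref{bounded} and Proposition \ref{unique}. So $\Phi$ extends continuously to the metrizable space $\mathcal M(P)$. Define $U_\sigma$ for all $\sigma$ by \eqref{equiv}. It is jointly continuous in $(\sigma,z)$. By dominated convergence it is a solution, and Lemma \ref{bounded} extends to all $\sigma$. In particular $\inf U_\sigma=0$. The estimate \eqref{rate} is uniform over $\Gamma$-tempered solutions, so $\sigma(\cdot)$ is continuous on this class under pointwise convergence. Hence $\sigma(U_\sigma)=\sigma$, and $\sigma\mapsto U_\sigma$ is injective.

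\smallskip
{\it Completeness.} Let $U$ be a solution on $\X$ that takes a value below $\eps_1$. By Proposition \ref{decay}, all its translates are tempered. For $t\ge0$ let $\sigma_t$ be the measure of $U(\cdot-t\e_0)$. Apply Proposition \ref{unique} to constant sequences, with $k=1$. By \eqref{pos} and continuity, $U(\cdot-t\e_0)=U_{\sigma_t}$ on $\HH$. Thus $U=U_{e^{-t\omega}\sigma_t}$ on $\HH-t\e_0$. Since the measure depends only on the values on $\HH$, we have $e^{-t\omega}\sigma_t=\sigma_0$. Letting $t\to\infty$ gives $U=U_{\sigma_0}$.

\smallskip
{\it Continuity of the inverse.} Suppose $U_{\sigma_j}\to U_\sigma$ locally uniformly. At some fixed point, $U_{\sigma_j}<\eps_1$ for all large $j$. So these solutions are tempered with a common constant, and $\sigma_j\to\sigma$.

\smallskip
{\it Assertion (iii).} Clearly $\Phi(0)=0$. If $\Phi(\sigma)=0$, then $U_\sigma=0$ on $\HH$ by \eqref{pos}, so $\sigma=0$. If $\Phi(\sigma)<\eps_1$, then $|\sigma|\le C$ by Proposition \ref{decay} and Lemma \ref{sqrt}. The first equivalence follows from the compactness of $\{|\sigma|\le C\}$.

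In the monotone case, let $l>0$ be either the infimum of a solution on $\R^{1+n}$ or the number $\liminf_{|\sigma|\to\infty}\Phi(\sigma)\ge\eps_1$. Fatou's lemma in \eqref{conv} gives $l\ge l+(b(l)-d(l))/\eta$. As $b>d$ on $(0,u_+)$, we get $l=u_+$. Also $\Phi(\sigma)<u_+$ for every $\sigma$, since equality would force $U_\sigma=u_+$ on $\HH$, which is not tempered. Compactness gives the second equivalence.

\medskip\noindent{\bf Step 5. Symmetry without monotonicity}\medskip

The following proposition completes the proof of Theorem \ref{main}.

\begin{proposition}
A solution $U$ on $\R^{1+n}$ with $\inf U<\eps_1$ is constant along $E^\perp$.
\end{proposition}

\begin{proof}
Let $U_*$ and $U^*$ be the infimum and supremum of $U(\cdot+v)$ over $v\in E^\perp$. They are semicontinuous functions on $\X$. By Proposition \ref{harnack}, $\eps_0U^*\le U_*$. By \eqref{sandwich}, $\widetilde\T U_*\le U_*$ and $\widetilde\T(\eps_0U^*)\ge\eps_0U^*$. So $\widetilde\T^kU_*$ decreases to a quasi-solution $V$ on $\X$ with
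\[
\eps_0U^*\le V\le U_*.
\]
Apply Proposition \ref{decay} at a point where $V<\eps_1$. It bounds $U^*$ almost everywhere, and hence everywhere, since $U^*$ is lower semicontinuous. Thus $U^*$ and $V$ are tempered.

Fix $v\in E^\perp$, and put
\[
W(z)=\sup_{v'\in E^\perp}|U(z+v'+v)-U(z+v')|,\qquad z\in\X.
\]
By \eqref{lip}, $W$ is a subsolution, and $W\le V/\eps_0$. For every $l\ge1$,
\[
0\le\K^lU-U\le C\sum_{i=1}^l\K^i(V^2).
\]
In $\K^lU$, integrate first over the $E^\perp$-components of the marked steps. They are independent and uniform on $Q_*$. On a regular path, the coordinates of their sum are independent, with symmetric unimodal densities bounded by $Cl^{-1/2}$. Translation by $v$ therefore changes the law of the sum by at most $C|v|l^{-1/2}$ in total variation. Hence
\[
W\le Cl^{-1/2}\K^lV+C\K^l_{\rm irr}V+C\sum_{i=1}^l\K^i(V^2),
\]
where $\K^l_{\rm irr}$ is the part of $\K^l$ due to paths that are not regular.

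Take $l=\lceil\log^2(2N)\rceil$. By (N3), $a_N(\K^l_{\rm irr}V)\to0$. By (N2), for tempered $Y$ and $i\le l$,
\[
a_N(\K^iY)\le2a_{N+i}(Y)+C\frac{\log^4N}N\mu_{N+i}(Y)+CN^{-10}.
\]
Lemma \ref{sqrt} and \eqref{rsmall} now give
\[
a_N(W)\le\frac C{\log N}+C\frac{\log^6N}{\sqrt N}+o(1)\to0 .
\]
By Lemma \ref{PL}, $W(0)=0$. The same argument applies to every translate of $U$.
\end{proof}

\noindent{\bf Step 6. Traveling waves and the Cauchy problem}\medskip

\noindent{\bf Proof of Theorem \ref{waves}}. By \eqref{formula} and injectivity, $u_\sigma$ is invariant under a line of translations $\R(s,v)$ exactly when $\omega(p)s+p\cdot v=0$ on the support of $\sigma$. The line $\R(1,-\cc)$ gives the first assertion. Likewise, $u_\sigma$ is planar exactly when $\sigma$ is carried by a line through $0$.

On $(0,\lambda_*(\e)]$, the function $\omega(\lambda\e)/\lambda$ decreases strictly from $\infty$ to $c_*(\e)>0$. So the ray in direction $\e$ meets $P_\cc$ once if $\cc\cdot\e\ge c_*(\e)$, and otherwise not at all. In particular a line through $0$ meets $P_\cc$ at most once. This settles the cases $\Theta(\cc)\ne1$. If $\Theta(\cc)=1$, the strictly convex function $\omega(p)-\cc\cdot p$ is nonnegative on $\N^\circ$, and so has only one zero. Multiplying a Dirac mass by a positive constant amounts to a translation. \hfill$\square$

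\medskip
\noindent{\bf Proof of Theorem \ref{cauchy}}. The solution exists and stays in $[0,M]$, by Picard iteration in Duhamel's formula. Extend it by $0$ for $t<-\tau$. It then satisfies \eqref{conv} at time $t\ge0$ up to an error $O(e^{-\eta t})$. Put
\[
\varpi(\eps)=\limsup_{t\to\infty}\ \sup_{x\in\R^n,\ |y|\le\eps}|u((t,x)+y)-u(t,x)|.
\]
By hypothesis $K_2$ is absolutely continuous. The measure $K_1$ has mass at most $1$, so by \eqref{pos} its singular part has mass $\varrho<1$. Continuity of translation in $L^1$ gives $\varpi(\eps)\le\varrho\,\varpi(\eps)+o(1)$ as $\eps\to0$. Thus $\varpi(\eps)\to0$. The Arzel\`a--Ascoli argument yields a locally uniform limit along a subsequence, and this limit is an entire solution. Theorems \ref{main} and \ref{sym} now give the first assertion and the flattening for $v\in E^\perp$.

If $v\notin E^\perp$, choose a small $p\in\N^\circ$ with $p\cdot v\ne0$ and $\gamma(p)>0$. The contraction argument in Lemma \ref{atoms} does not use (J$_2$). It gives a solution $\phi(\omega(p)t+p\cdot x)$ with $\phi(s)\sim e^s$ as $s\to-\infty$. For this solution, $\sup_x|u(t,x+v)-u(t,x)|$ is a positive constant. \hfill$\square$

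\section{Applications and Concluding Remark}

\subsection{Nicholson's blowflies equation}

Consider
\begin{equation}\label{nich}
u_t-J\ast u+u+\delta u=\mathsf p\int_{\R^n}f_\beta(y)\,u(t-\tau,x-y)e^{-au(t-\tau,x-y)}dy,
\end{equation}
with $a>0$ and $\mathsf p>\delta>0$. Its positive equilibrium is $u_+=a^{-1}\ln(\mathsf p/\delta)$. The birth rate is monotone on $[0,u_+]$ only for $\mathsf p/\delta\le e$, which is the range treated in \cite{HMW}.

\begin{theorem}
Assume (J$_2$). For all $\mathsf p>\delta$ and $\tau,\beta\ge0$, the bounded nonnegative entire solutions of \eqref{nich} with infimum $0$ are exactly the $u_\sigma$, $\sigma\in\mathcal M(P)$, and Theorem \ref{waves} describes all traveling waves. If $\mathsf p/\delta\le e^2$, the only other bounded nonnegative entire solution is $u_+$.
\end{theorem}

\begin{proof}
We have $|1-au|e^{-au}\le1$ for $u\ge0$, and $b$ is concave on $[0,2/a]$. So (H$_1$)--(H$_3$) hold for every $M\ge\mathsf p/(ae\delta)$. By Theorem \ref{main}(ii) and density, $\Phi$ does not depend on $M$.

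Let $\mathsf p/\delta\le e^2$, that is, $au_+\le2$, and put $G=b/\delta$. For $0<s<u_+$,
\[
e^{as}<\frac{2+as}{2-as}\le\frac{u_++s}{u_+-s}.
\]
Since $G(u_+\pm s)=(u_+\pm s)e^{\mp as}$, it follows that $|G(u)-u_+|<|u-u_+|$ for all positive $u\ne u_+$. If $I=[\inf u,\sup u]\subset(0,\infty)$, then \eqref{conv} gives $\min_IG\le\inf u$ and $\sup u\le\max_IG$. So $I\subset G(I)$, which forces $I=\{u_+\}$.
\end{proof}

\subsection{Fisher-KPP equation with light, heavy and mixed tails}

For
\begin{equation}\label{kpp}
u_t=J\ast u-u+u(1-u),\qquad0\le u\le1,
\end{equation}
we have $\omega(p)=\int J(y)e^{-p\cdot y}dy$. Theorems \ref{main}--\ref{waves} give the following.

\begin{theorem}
\
\begin{enumerate}
\item[$\bullet$] If $J$ is radial and has all exponential moments, the entire solutions $u\not\equiv1$ of \eqref{kpp} correspond to the finite nonnegative measures on the closed ball $\{|p|\le\lambda_*\}$. Every traveling wave of speed $c_*$ is planar.
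\item[$\bullet$] If $J(x)=J_1(x_1)J'(x_2,\dots,x_n)$ and $J'$ has no exponential moment, every entire solution depends only on $(t,x_1)$. In particular, there is no nonplanar wave of any speed.
\item[$\bullet$] If $J$ has no exponential moment, the only entire solutions are $0$, $1$ and $(1+se^{-t})^{-1}$, $s>0$. The same is true for $u_t+(-\Delta)^{\alpha/2}u=u(1-u)$ with $0<\alpha<2$.
\end{enumerate}
\end{theorem}

The expansion $\hat J(\xi)=1-k|\xi|^\alpha+o(|\xi|^\alpha)$ with $k>0$ and $\alpha<2$, considered in \cite{HMW}, implies infinite variance in every direction. If it is imposed on $J$, we are in the third case. If it is imposed only on the transverse factor $J'$, we are in the second.

\subsection{Concluding Remark}

Two questions are not settled here. First, (J$_2$) can fail for kernels such as $e^{-|x|}(1+|x|)^{-q}$, whose minimal speed may be attained on the boundary of $\N$. Theorem \ref{sym} covers these kernels, but we do not classify their solutions on $\R\times E$. Second, when $b$ is not monotone we do not describe in general the solutions with $\inf u\ge\eps_1$. They include the periodic solutions of the underlying delay equation, and they describe the dynamics after the invasion has passed.

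\end{document}
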